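\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Po}{\mathcal{P}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[A class number formula for local systems]{A class number formula and Weil bounds
for local systems with prescribed ramification on a curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

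\begin{abstract}
We consider the Frobenius-invariant $\ell$-adic local systems on a curve over $\F_q$
with prescribed local monodromy, which is to be finite and in general position but may
be arbitrarily wild. In genus zero we also assume an inequality for the conductors.
Each such local system has a class number, and we prove that the reciprocals of these
class numbers add up to $1$. It follows that the local systems exist without any extension
of $\F_q$, and that their number lies between $(\sqrt q-1)^d$ and $(\sqrt q+1)^d$,
where $d$ is the dimension of their deformation spaces. The proofs rest on the Langlands
correspondence, Rankin--Selberg theory, and a Poincar\'e series all of whose Kloosterman
terms vanish.
\end{abstract}
\maketitle

\section{Introduction}
If the ramification of an $\ell$-adic local system on a curve over $\F_q$ is specified
in advance, how many choices are there for the local system, and need there be any?
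In rank one this is answered by class field theory. There is a single obstruction, and
when it vanishes the number of choices is the class number of the curve. By Weil's
theorem this lies between $(\sqrt q-1)^{2g}$ and $(\sqrt q+1)^{2g}$, where $g$ is the genus.
We show that the answer takes the same form in every rank, for finite local monodromy
in general position, subject to one inequality in genus zero. There is no restriction on
$q$, on the characteristic, or on how wild the ramification is.

Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over $\F_q$,
with function field $K$. For a place $v$ we write $\OO_v\subset K_v$ for the completed
local ring and field, and $I_v$ for the inertia group. Fix a prime $\ell\nmid q$ and an
isomorphism $\Ql\cong\C$. A \emph{local type} of rank $n$ at $v$ is an $n$-dimensional
representation of $I_v$ which has open kernel and extends to the Weil group of $K_v$.
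A \emph{type} of rank $n$ is a family $V=(V_v)$ of local types of rank $n$, almost all
of them trivial.

Let $E(V)$ be the set of geometrically irreducible continuous $\Ql$-representations
$\rho$ of the Weil group of $K$ with $\rho|_{I_v}\cong V_v$ for all $v$, up to isomorphism
and twisting by characters which factor through the degree. These correspond to the
irreducible local systems over $\overline{\F}_q$ which have local monodromy $V$ and are
fixed by Frobenius, see \cite{Deligne}.

Local class field theory turns $\det V_v$ into a character of $\OO_v^*$, and we set
\[
\delta(V)=\prod_v \det V_v|_{\F_q^*}.
\]
If $V$ comes from a global representation, then $\delta(V)=1$ by the reciprocity law.
A \emph{proper subtype} of $V$ is a type $V'$ of rank strictly between $0$ and $n$, such
that $V'_v$ is a summand of $V_v$ for each $v$. We call $V$ \emph{primitive} if
$\delta(V)=1$ and $\delta(V')\ne1$ for all proper subtypes $V'$. It is in \emph{general
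position} if it is primitive over every finite extension of $\F_q$. For tame types this
kind of condition appears in \cite[2.10]{Deligne}. It holds whenever $\delta(V)=1$ and one
of the $V_v$ is irreducible.

Given $\rho\in E(V)$, let $H^1(\rho)=H^1(C\otimes\overline{\F}_q,\iota_*\End\rho)$,
where $\iota$ is the inclusion of the open set on which $\rho$ is unramified. Write $a(A,B)$
for the Artin conductor of $\Hom(A,B)$. By the Euler--Poincar\'e formula $H^1(\rho)$ has dimension
\[
d(V)=2+(2g_C-2)n^2+\sum_v \deg v\cdot a(V_v,V_v).
\]
We define the \emph{class number} of $\rho$ by
\[
h(\rho)=\det\bigl(1-\Frob\mid H^1(\rho)\bigr).
\]
In rank one it is the class number of $C$. In general $H^1(\rho)$ is pure of weight one
\cite{WeilII,Lafforgue}, and it has a perfect alternating pairing with values in $\Ql(-1)$.
Hence the eigenvalues of Frobenius fall into $d(V)/2$ complex conjugate pairs, and $h(\rho)$
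is a real number with
\begin{equation}\label{e:weil}
(\sqrt q-1)^{d(V)}\le h(\rho)\le(\sqrt q+1)^{d(V)}.
\end{equation}

We need one more invariant. Put
\[
c(V_v)=\min_A\frac{a(V_v,A)}{n\dim A},
\qquad
\kappa(V)=2g_C-2+\sum_v\deg v\cdot c(V_v),
\]
where $A$ runs through the irreducible summands of $V_v$. The condition $\kappa(V)\ge0$ is
automatic if $g_C\ge1$. If $V_v$ is tame, then $c(V_v)=1-m_v/n$, where $m_v$ is the largest
multiplicity of a character in $V_v$. Thus for tame types on $\PP^1$ the condition reads
$\sum_v\deg v\cdot(n-m_v)\ge2n$, which is the inequality at which Katz's algorithm
\cite{Katz} comes to a halt. The minimum defining $c(V_v)$ is taken from Arinkin's
extension of that algorithm to irregular connections \cite[\S4]{Arinkin}.

We can now state the class number formula.

\begin{thm}\label{t:mass}
If $V$ is a type in general position and $\kappa(V)\ge0$, then
\[
\sum_{\rho\in E(V)}\frac1{h(\rho)}=1.
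\]
\end{thm}

In other words, the number of local systems is the harmonic mean of their class numbers.
Combined with (\ref{e:weil}), this has the following consequence.

\begin{cor}\label{c:weil}
If $V$ is in general position and $\kappa(V)\ge0$, then $E(V)$ is nonempty, and
\[
(\sqrt q-1)^{d(V)}\le|E(V)|\le(\sqrt q+1)^{d(V)}.
\]
\end{cor}

Both bounds are attained in rank one, by minimal and maximal curves. Extension of constants
changes neither the hypotheses nor $d=d(V)$. Therefore the $m$th power of Frobenius has at
least one fixed point for every $m\ge1$, and the number of its fixed points is
$q^{md/2}+O(q^{m(d-1)/2})$, with an implied constant depending only on $d$.

For example, take $C=\PP^1$, and let $V$ be trivial away from $\infty$, with $V_\infty$
irreducible and $\delta(V)=1$. The question is then whether $V_\infty$ extends to a local system
on the affine line. A necessary condition is $d(V)\ge0$, that is,
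$a(V_\infty,V_\infty)\ge2n^2-2$. By the corollary $a(V_\infty,V_\infty)\ge2n^2$ is sufficient,
and the extension can then be found over $\F_q$ itself. If $q$ is odd, $n=2$ and $V_\infty$ has
Swan conductor $5$, then $a(V_\infty,V_\infty)=8$ and $d(V)=2$, so the number of extensions
satisfies Hasse's bound for the number of points on an elliptic curve.

The problem of counting $E(V)$ goes back to Drinfeld \cite{Drinfeld}, who dealt with unramified
local systems of rank two. Deligne \cite{Deligne} posed it for arbitrary local monodromy, and
conjectured that the counts over the fields $\F_{q^m}$ obey a formula of Lefschetz type. The
cases which have been computed lead one to expect the leading term $q^{md/2}$. Formulas have
been obtained by Deligne and Flicker \cite{DF} for principal unipotent monodromy, and by Arinkin
\cite[Th\'eor\`eme 3.5]{Deligne} for split tame types in general position. Yu has treated the
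unramified case \cite{Yu1}, the tame regular semisimple case in general position \cite{Yu2},
and the tame case in rank two \cite{Yu3}. Recently Abe and Yu \cite{AY} have expressed the tame
count as a trace on the cohomology of a $p$-adic moduli space. With wild ramification, as far
as we know, only special types have been studied in arbitrary rank, such as the simple supercuspidal
ones in \cite{Gross}. Corollary~\ref{c:weil} establishes the expected leading term for all types
satisfying its hypotheses, and gives explicit bounds for each individual $q$. We do not address
the Lefschetz property.

Theorem~\ref{t:mass} resembles the Atiyah--Bott fixed point formula for the structure sheaf of
a variety with tangent spaces $H^1(\rho)$. The idea that such a formula should apply to Frobenius
acting on local systems can be found in Frenkel and Ng\^o \cite[\S6]{FN}. Our proof does not
use any moduli space.

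For existence alone a weaker hypothesis is enough. We say that a representation of
$\GL_n(K_v)$ \emph{has type} $V_v$ if its Langlands parameter has zero monodromy operator and
restricts to $V_v$ on $I_v$.

\begin{thm}\label{t:exist}
If $V$ is a primitive type of rank $n$ and $\kappa(V)\ge0$, then there is a cuspidal automorphic
representation $\pi$ of $\GL_n$ over $K$ such that $\pi_v$ has type $V_v$ for every $v$.
\end{thm}

The type of a supercuspidal representation is a sum of distinct irreducible representations
which are permuted transitively by Frobenius. It therefore has no proper nonzero summand which
is a local type, and $c(V_v)=a(V_v,V_v)/n^2$. Thus the theorem has the following special case.

\begin{cor}\label{c:super}
Let $S$ be a nonempty finite set of places, and let $\sigma_v$ \textup{(}$v\in S$\textup{)} be
supercuspidal representations of $\GL_n(K_v)$, the product of whose central characters is trivial
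on $\F_q^*$. If $g_C=0$, assume that their Rankin--Selberg conductors satisfy
$\sum_{v\in S}\deg v\cdot a(\sigma_v\times\sigma_v^\vee)\ge2n^2$. Then there is a cuspidal
automorphic representation $\pi$, unramified at every place outside $S$, such that $\pi_v$ is an
unramified twist of $\sigma_v$ for all $v\in S$.
\end{cor}

The globalization theorems of Henniart and Lomel\'{\i} \cite{HL} and of Gan and Lomel\'{\i}
\cite{GanL} also use Poincar\'e series, but they allow some ramification outside $S$. Note that if
the inequality in the corollary fails then $d(V)<2$, so that $E(V)$ can only contain rigid local systems.

The weights $1/h(\rho)$ make $E(V)$ into a probability space. Our last theorem says that the low
moments of the Frobenius classes at unramified places are exactly those of the Sato--Tate measure.
If $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ is a sequence of integers with sum zero, let $s_\lambda$
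be the corresponding irreducible character of $\mathrm{PGL}_n(\C)$.

\begin{thm}\label{t:hecke}
Let $V$ be in general position. Let $x_1,\dots,x_r$ \textup{(}$r\ge1$\textup{)} be distinct places
at which $V$ is trivial, and let $\lambda^{(1)},\dots,\lambda^{(r)}$ be nonzero sequences as above,
with $\sum_k|\lambda^{(k)}_n|\deg x_k<\kappa(V)$. Then
\[
\sum_{\rho\in E(V)}\frac1{h(\rho)}\prod_{k=1}^r s_{\lambda^{(k)}}\bigl(\rho(\Frob_{x_k})\bigr)=0.
\]
\end{thm}

We have not treated local monodromy with a nontrivial unipotent part, nor types which fail to be
primitive, nor types on $\PP^1$ with $\kappa(V)<0$. In the last case there may be no irreducible
local systems at all, as happens for $n\ge2$ when there are just two tamely ramified geometric points.
We expect this to be the only way in which the formula can fail.

\begin{conj}
If $V$ is in general position and $E(V)$ becomes nonempty over some finite extension of $\F_q$,
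then $\sum_{\rho\in E(V)}1/h(\rho)=1$.
\end{conj}

Section~\ref{s:cond} contains an inequality for Artin conductors. In Section~\ref{s:whit} we attach
a compactly supported Whittaker function to each local type, and in Section~\ref{s:kloo} we bound the
support of its Kloosterman integrals. Here we use the functional equation for $\GL_n\times\GL_j$ to
control a Whittaker function on certain Bruhat cells, a device familiar from the local converse theorem
\cite{Henniart}. For $\mathrm{PGL}_2$, the Kloosterman sums attached to prescribed local components have
been studied by Hu, Petrow and Young \cite{HPY}. In Section~\ref{s:poin} we form the Poincar\'e series
and compute its first Fourier coefficient. The theorems are obtained in Section~\ref{s:proofs} by
expanding this series in cusp forms.

\section{Conductors of pairs}\label{s:cond}
In Sections~\ref{s:cond}--\ref{s:kloo} we work with a single completion $F$ of $K$, with inertia
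group $I$. Representations of $I$ are understood to be finite-dimensional, with open kernel.

Let $V$ and $V'$ be nonzero representations of $I$, of dimensions $n$ and $j$. We write $[V:A]$ for
the multiplicity in $V$ of an irreducible representation $A$, and we say that $V'$ is \emph{proportional}
to $V$ if $[V':A]/j=[V:A]/n$ for all $A$. The tree which occurs in the next proof is the one underlying
Heiermann's ultrametric on irreducible representations, see \cite{Heiermann,BH}.

\begin{lem}\label{l:tree}
If $V'$ is not proportional to $V$, then there is an irreducible representation $A$ of $I$ with
\[
\frac{[V':A]}{j}<\frac{[V:A]}{n}
\quad\text{and}\quad
\frac{a(V',A)}{j}>\frac{a(V,A)}{n}.
\]
\end{lem}

\begin{proof}
Let $D$ be a finite quotient of $I$ through which $V$ and $V'$ factor, and let
$D=D_0\supseteq D_1\supseteq\dots\supseteq D_s=1$ be its lower ramification groups. By an \emph{orbit of
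level} $i$ we mean a $D$-conjugacy class $\Omega$ of irreducible representations of the normal subgroup
$D_i$. Let $|\Omega|$ be the sum of the squares of their dimensions, and let $V(\Omega)$ be the sum of the
corresponding isotypic components of $V$.

By Clifford's theorem, an irreducible representation $A$ of $D$ restricts on $D_i$ to a multiple of the sum
of the members of one orbit $\Omega_i(A)$. Hence
\[
\dim\Hom_{D_i}(V,A)=\frac{\dim V(\Omega_i(A))\cdot\dim A}{|\Omega_i(A)|},
\]
and similarly for $V'$. The Artin conductor of a representation $M$ of $D$ is
$\sum_i[D:D_i]^{-1}\dim(M/M^{D_i})$. Setting $e(\Omega)=\dim V(\Omega)/n-\dim V'(\Omega)/j$, we find that
\begin{equation}\label{e:diff}
\frac{a(V',A)}{j}-\frac{a(V,A)}{n}
=\dim A\sum_{i=0}^{s}\frac{e(\Omega_i(A))}{[D:D_i]\,|\Omega_i(A)|}.
\end{equation}

Each orbit of level $i<s$ lies over a unique orbit of level $i+1$, and the value of $e$ on an orbit of
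positive level is the sum of its values on the orbits lying over it. Now $e$ vanishes on the only orbit of
level $s$, and by hypothesis it does not vanish identically on level $0$. Let $i$ be the largest level on which
it is not identically zero. Its values on this level add up to zero, so one of them is positive, say
$e(\Omega_i)>0$. Choose orbits $\Omega_{i-1},\dots,\Omega_0$ in turn, each lying over the previous one and
each with $e>0$. Then $\Omega_0$ consists of a single irreducible representation $A$ of $D$. The first
inequality says that $e(\Omega_0)>0$. The second holds since all terms on the right of (\ref{e:diff}) are
non-negative and the first one is positive.
\end{proof}

\begin{cor}\label{c:tree}
If $j<n$, then there is an irreducible representation $A$ of $I$ with $[V':A]<[V:A]$ and
$a(V',A)/\dim A\ge j\,c(V)$. Unless $V'$ is proportional to $V$, the last inequality can be taken to be strict.
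\end{cor}

\begin{proof}
If $V'$ is proportional to $V$, any irreducible summand of $V$ will do. Otherwise take $A$ as in the lemma,
and observe that it is a summand of $V$.
\end{proof}

\section{Averages of Whittaker functions}\label{s:whit}
Let $\OO$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and let $q_F$ be the order of the
residue field. We put $T=q_F^{-s}$. Fix a nontrivial character $\psi$ of $F$, and let $\nu(\psi)$ be the
largest integer $\nu$ such that $\psi$ is trivial on $\varpi^{-\nu}\OO$. Let $G_n=\GL_n(F)$, let $N_n$ be the
group of upper unitriangular matrices, and let $P_n$ be the group of invertible matrices with last row
$e_n=(0,\dots,0,1)$. For $u\in N_n$ we write $\psi(u)=\psi(\sum_iu_{i,i+1})$.

A \emph{Whittaker function} is a function $W$ on $G_n$ which is right invariant under an open subgroup, and
satisfies $W(ug)=\psi(u)W(g)$ for $u\in N_n$. We recall that there is a constant $c_0$, depending only on
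$\psi$ and the open subgroup, such that
\begin{equation}\label{e:supp}
W(u\diag(a_1,\dots,a_n)k)\ne0\ \Longrightarrow\ |a_i|\le c_0|a_{i+1}|\quad(1\le i<n)
\end{equation}
for $u\in N_n$ and $k\in\GL_n(\OO)$. Thus, on the support of $W$, fixing $|\det g|$ and bounding either
$|a_n|$ from above or $|a_1|$ from below confines $g$ to a set which is compact modulo $N_n$.

We denote the Whittaker model of an irreducible generic representation $\pi$ by $\WW(\pi,\psi)$. Let
$\Phi$ be the characteristic function of $\OO^n$, and for Whittaker functions $W$ and $W'$ let
\[
\Psi(s,W,W')=\int_{N_n\backslash G_n}W(g)\overline{W'(g)}\,\Phi(e_ng)\,|\det g|^s\,dg.
\]
For $1\le j<n$, $h\in G_j$ and a $j\times(n-j)$ matrix $x$, let
\[
w(h,x)=\begin{pmatrix}0&1_{n-j}\\ h&hx\end{pmatrix}.
\]
We write $x=(\xi,x')$, where $\xi$ is the first column of $x$.

\begin{thm}[Jacquet, Piatetski-Shapiro and Shalika]\label{t:jpss}
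Let $\pi$ and $\tau$ be irreducible generic representations of $G_n$ and $G_j$, and let $W\in\WW(\pi,\psi)$.

\textup{(i)} If $j=n$, $\tau$ is unitary and $W'\in\WW(\tau,\psi)$, then $\Psi(s,W,W')$ converges for
$\operatorname{Re}s\gg0$, and is the product of $L(s,\pi\times\tau^\vee)$ and a Laurent polynomial in $T$.

\textup{(ii)} If $j<n$ and $W'\in\WW(\tau^\vee,\psi^{-1})$, then
\[
\int_{N_j\backslash G_j}\int W\bigl(w(h,(0,x'))\bigr)\,W'(h)\,|\det h|^{s-1+(n-j)/2}\,dx'\,dh
\]
converges for $\operatorname{Re}s\ll0$. As a rational function of $T$ it is equal to
\[
\gamma(s,\pi\times\tau^\vee,\psi)\int_{N_j\backslash G_j}W(\diag(h,1_{n-j}))\,W'(h)\,|\det h|^{s-(n-j)/2}\,dh,
\]
up to a nonzero constant depending only on the measures and on the values of the central characters at $-1$. Here
\[
\gamma(s,\pi\times\tau^\vee,\psi)=\varepsilon(s,\pi\times\tau^\vee,\psi)\,
\frac{L(1-s,\tau\times\pi^\vee)}{L(s,\pi\times\tau^\vee)}.
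\]

\textup{(iii)} If $J$ is a nonzero Whittaker function on $G_j$ with compact support modulo $N_j$, then
$\int_{N_j\backslash G_j}JW'\ne0$ for some irreducible generic $\tau$ and some $W'\in\WW(\tau^\vee,\psi^{-1})$.
\end{thm}

Parts (i) and (ii) are \cite[Theorem 2.7]{JPS2}. In (ii) we have written the dual integral in terms of $W$ and
$W'$ themselves, by substituting $w_j{}^th^{-1}$ for $h$, where $w_j$ is the antidiagonal permutation matrix.
For (iii) see \cite[\S3]{JPS1}. By the local Langlands correspondence \cite{LRS}, the $L$- and
$\varepsilon$-factors are those of the tensor product of the parameters, and we use the same letter for a
supercuspidal representation and its parameter.

Now let $V$ be a local type of rank $n$. It is the restriction to $I$ of a representation
$\bigoplus_i\sigma_i^{m_i}$ of the Weil group, in which the $\sigma_i$ are irreducible and unitary, and none is
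an unramified twist of another. Let $n_i=\dim\sigma_i$, and let $t_i$ be the number of unramified characters
$\eta$ with $\sigma_i\otimes\eta\cong\sigma_i$. The restriction of $\sigma_i$ to $I$ is a sum of $t_i$ distinct
irreducible representations, conjugate under Frobenius, and each of them has multiplicity $m_i$ in $V$.

Given complex numbers $y_{ik}$ ($1\le k\le m_i$) of absolute value $1$, normalized parabolic induction from
the supercuspidal representations $\sigma_i\otimes y_{ik}^{\val\det}$ gives an irreducible tempered generic
representation of $G_n$. Its isomorphism class depends only on the conjugacy class of the element
\[
Y=(Y_i)\in H=\prod_iU(m_i),\qquad Y_i=\diag(y_{i1}^{t_i},\dots,y_{im_i}^{t_i}).
\]
We denote it by $\pi_Y$, and its central character by $\omega_Y$. These are all the tempered representations
of type $V$. We give $H$ its Haar probability measure, and call a class function on $H$ \emph{regular} if it is
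a Laurent polynomial in the eigenvalues of the $Y_i$.

If $\tau$ is an irreducible generic representation of $G_j$, then
\begin{equation}\label{e:L}
L(s,\tau\times\pi_Y^\vee)=\prod_i\prod_{b\in B_i}\det(1-b\,T^{t_i}Y_i^{-1})^{-1}.
\end{equation}
Here $B_i$ is a list of complex numbers depending on $\tau$. It has one entry for each indecomposable summand of
the parameter of $\tau$ which is built from unramified twists of $\sigma_i$. If $\tau=\pi_X$ with $X\in H$, then
$B_i$ is the list of eigenvalues of $X_i$. In the same way, $1/L(s,\pi_Y\times\tau^\vee)$ is a polynomial in $T$
and the eigenvalues of the $Y_i$. The rule for twisting an $\varepsilon$-factor by an unramified character shows
that, for $z\in F^*$, the product $\omega_Y(z)\,\varepsilon(s,\pi_Y\times\tau^\vee,\psi)$ is a monomial in $T$,
independent of $Y$, times
\begin{equation}\label{e:eps}
\prod_i(\det Y_i)^{e_i/t_i},\qquad e_i=a(\sigma_i\times\tau^\vee)+n_i\bigl(j\,\nu(\psi)+\val z\bigr).
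\end{equation}
The exponents $e_i/t_i$ are integers, since the product depends only on the isomorphism class of $\pi_Y$.

\begin{lem}\label{l:cauchy}
Let $R$ be a symmetric polynomial in the eigenvalues of $Y\in U(m)$, and let $r\le m$. Then, as power series
in $b_1,\dots,b_r$,
\[
\int_{U(m)}R(Y)\prod_{k=1}^r\det(1-b_kY^{-1})^{-1}\,dY=R(b_1,\dots,b_r,0,\dots,0).
\]
In particular the integral is zero if $r<m$ and $R$ is divisible by $\det Y$.
\end{lem}

\begin{proof}
By Cauchy's identity the product is $\sum_\mu s_\mu(b_1,\dots,b_r)\overline{s_\mu(Y)}$, the sum being over
partitions with at most $m$ parts. The Schur polynomials $s_\mu$ form an orthonormal basis of the symmetric polynomials.
\end{proof}

\begin{lem}\label{l:family}
There are functions $W_Y\in\WW(\pi_Y,\psi)$, for $Y\in H$, with the following properties.

\textup{(a)} They are all right invariant under one open subgroup, and $W_Y(1)=1$.

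\textup{(b)} For each $g\in G_n$ the function $Y\mapsto W_Y(g)$ is regular, and it is homogeneous of degree
$\val\det g$ in the $y_{ik}$.

\textup{(c)} The restriction $\phi$ of $W_Y$ to $P_n$ is independent of $Y$. Its support is compact modulo
$N_n$, and lies in the set where $|\det|=1$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the representation of $P_n$ compactly induced from the character $\psi$ of $N_n$. Choose
$\phi\in\mathcal S$ with $\phi(1)=1$, supported where $|\det|=1$.

Let $\Lambda$ be the ring of Laurent polynomials in the $y_{ik}$. Carrying out the induction with the $y_{ik}$
as indeterminates, we obtain a smooth representation $M$ of $G_n$ over $\Lambda$ which specializes to each $\pi_Y$.
By the theory of derivatives \cite[\S\S3, 4]{BZ}, the module of coinvariants $M_{N_n,\psi}$ is free of rank one
over $\Lambda$, and there is an embedding of $P_n$-modules $\mathcal S\otimes M_{N_n,\psi}\to M$ which induces an
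isomorphism on coinvariants. Hence there are a $\Lambda$-linear Whittaker functional $\theta:M\to\Lambda$ and a
vector $m_0\in M$ with $\theta(pm_0)=\phi(p)$ for all $p\in P_n$.

Define $W_Y(g)$ by specializing $\theta(gm_0)$. An element of $\WW(\pi_Y,\psi)$ is determined by its restriction
to $P_n$ \cite[\S4]{BZ}, so $W_Y$ depends only on the isomorphism class of $\pi_Y$, and therefore $W_Y(g)$ is regular.
For the same reason, multiplying all the $y_{ik}$ by $\zeta$ multiplies $W_Y(g)$ by $\zeta^{\val\det g}$.
\end{proof}

If $V$ is trivial and $\nu(\psi)=0$, there is another choice for $W_Y$, namely the spherical vector with $W_Y(1)=1$.
We refer to this as the \emph{spherical case}. By Shintani's formula \cite{Shintani}, the value of $W_Y$ at
$\diag(\varpi^{\mu_1},\dots,\varpi^{\mu_n})$ is a constant multiple of $s_\mu(Y)$ if $\mu$ is dominant, and is zero
otherwise. Thus (a) and (b) hold. With either choice we define
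\[
f(g)=\int_HW_Y(g)\,dY.
\]
This is a Whittaker function with $f(1)=1$. By (b) it vanishes unless $|\det g|=1$, and $f(zg)=\det V(z)f(g)$ for
$z\in\OO^*$. In the spherical case $f$ is right invariant under $\GL_n(\OO)$ and is supported on $N_n\GL_n(\OO)$.

\begin{thm}\label{t:pair}
The function $f$ has compact support modulo $N_n$. If $\pi$ is an irreducible generic representation of $G_n$ and
$W\in\WW(\pi,\psi)$, then $\int_{N_n\backslash G_n}W\overline f=0$ unless $\pi$ has type $V$. If $\pi=\pi_X$ with
$X\in H$, then
\[
\int_{N_n\backslash G_n}W\overline f=\frac{\Psi(s,W,W_X)}{L(s,\pi\times\pi^\vee)}\bigg|_{s=0}.
\]
\end{thm}

\begin{proof}
By (\ref{e:supp}), (a) and (b), the integral $\Psi(s,W,W_Y)$ is a Laurent series in $T$ whose coefficients are regular
functions of $Y$. By (\ref{e:L}) the same is true of
\[
R(T,Y)=\Psi(s,W,W_Y)/L(s,\pi\times\pi_Y^\vee).
\]
The nonzero coefficients of $R$ vanish only on sets of measure zero, so there is a $Y$ at which none of them vanishes.
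Applying Theorem~\ref{t:jpss}(i) to this $Y$, we see that $R$ is a Laurent polynomial in $T$.

Let $\Phi_m$ be the characteristic function of $\varpi^{-m}\OO^n$. Using $\Phi_m$ in place of $\Phi$ multiplies
$\Psi(s,W,W_Y)$ by $T^{-nm}(\omega_Y(\varpi)/\omega_\pi(\varpi))^m$. We integrate over $H$, one coefficient at a time.
Since $f$ is supported where $|\det g|=1$, the result is
\begin{equation}\label{e:trunc}
\int_{N_n\backslash G_n}W(g)\overline{f(g)}\,\Phi_m(e_ng)\,dg
=T^{-nm}\int_H\Bigl(\frac{\omega_Y(\varpi)}{\omega_\pi(\varpi)}\Bigr)^mR(T,Y)\,L(s,\pi\times\pi_Y^\vee)\,dY.
\end{equation}
Now $\omega_Y(\varpi)$ is a constant times $\prod_i(\det Y_i)^{n_i/t_i}$. Thus for all large $m$ the function
$\omega_Y(\varpi)^mR(T,Y)$ is a polynomial in the eigenvalues of the $Y_i$, divisible by each $\det Y_i$. We take $m$
this large, and let $B_i$ be the lists in (\ref{e:L}) for $\tau=\pi$.

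If $|B_i|<m_i$ for some $i$, then (\ref{e:trunc}) is zero by Lemma~\ref{l:cauchy}. If not, the parameter of $\pi$ has
at least $m_i$ indecomposable summands built from twists of $\sigma_i$, for every $i$. Each has dimension at least $n_i$,
and $\sum_im_in_i=n$. Hence these summands are irreducible and there are no others, so that $\pi$ has type $V$.
If $\pi=\pi_X$, we evaluate (\ref{e:trunc}) by Lemma~\ref{l:cauchy} and then put $T=1$. This shows that its value is $R(1,X)$.

All that remains is to prove that the support of $f$ is compact modulo $N_n$. Take $W=W_X$ and let $X$ vary. The first
paragraph of the proof, applied on $H\times H$, shows that $R$ is a Laurent polynomial in $T$ with coefficients regular in
both $X$ and $Y$. Thus there is an integer $m'$, independent of $X$, such that (\ref{e:trunc}) is constant for $m\ge m'$.
Integrating over $X$, we deduce that
\[
\int_{N_n\backslash G_n}|f(g)|^2\,\Phi_m(e_ng)\,dg
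\]
is constant for $m\ge m'$. Therefore $f(g)=0$ unless $e_ng\in\varpi^{-m'}\OO^n$. This bounds $|a_n|$ in (\ref{e:supp}),
and the assertion follows.
\end{proof}

\section{Kloosterman integrals}\label{s:kloo}
We keep the notation of the last section. Fix $j$ with $1\le j<n$. For $z\in F^*$ and $h\in G_j$ define
\[
J(z,h)=\int f\bigl(z\,w(h,x)\bigr)\,\psi(-x_{j1})\,dx,
\]
the integral being over all $j\times(n-j)$ matrices $x$.

Suppose that $z$ is fixed and the integrand is nonzero. Then $\val\det h=-n\val z$. Moreover, since $f$ has compact support
modulo $N_n$, there is some $u\in N_j$ such that $(uh,uhx)$ lies in a fixed bounded set. It follows that $uh$ lies in a
compact subset of $G_j$, and that $x$ is bounded. Thus the integral converges, and $J(z,-)$ is a Whittaker function on $G_j$
with compact support modulo $N_j$. It is a finite sum of components $J_\chi(z,-)$, indexed by characters $\chi$ of $\OO^*$,
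with $J_\chi(z,ch)=\chi(c)J_\chi(z,h)$ for $c\in\OO^*$.

\begin{thm}\label{t:kloo}
If $J_\chi(z,h)\ne0$ for some $h$, then
\[
-\val z\ge j\,\bigl(c(V)+\nu(\psi)\bigr).
\]
If equality holds, then there is a local type $V'$ of rank $j$ which is proportional to $V$ and has $\det V'=\chi$.
\end{thm}

\begin{proof}
We begin with the spherical case, in which the right hand side is zero. If $z\,w(h,x)$ lies in $N_n\GL_n(\OO)$, then its
lower left $j\times j$ minor $\det(zh)$ is integral. This minor has valuation $-(n-j)\val z$, so $-\val z\ge0$. If
$\val z=0$ and $c\in\OO^*$, then $w(ch,x)=\diag(1_{n-j},c1_j)\,w(h,x)$ lies in $N_n\GL_n(\OO)$ exactly when $x$ is integral
and $h=uk$ with $u\in N_j$ and $k\in\GL_j(\OO)$. The value of $f$ at this point is $\psi(u)$. Thus $J(z,ch)$ is independent
of $c$, so $\chi$ is trivial and we can take $V'$ to be trivial.

Now suppose that the $W_Y$ are as in Lemma~\ref{l:family}. By Theorem~\ref{t:jpss}(iii) there are $\tau$ and
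$W'\in\WW(\tau^\vee,\psi^{-1})$ with $\int J_\chi(z,h)W'(h)\,dh\ne0$. The central character of $\tau$ must agree with
$\chi$ on $\OO^*$, so the integral is unchanged when $J_\chi$ is replaced by $J$. Hence there is a column $\xi$ for which
\begin{equation}\label{e:nonzero}
\int_{N_j\backslash G_j}\int f\bigl(z\,w(h,(\xi,x'))\bigr)\,W'(h)\,dx'\,dh\ne0.
\end{equation}
Define
\[
W_Y^\xi(g)=W_Y(gu_\xi),\qquad u_\xi=\begin{pmatrix}1_j&(\xi,0)\\0&1_{n-j}\end{pmatrix}\in N_n.
\]
Since $w(h,(\xi,x'))=w(h,(0,x'))\,u_\xi$, the left hand side of (\ref{e:nonzero}) is equal to
$\int_H\omega_Y(z)D_Y\,dY$, where
\[
D_Y=\int_{\val\det h=-n\val z}\int W_Y^\xi\bigl(w(h,(0,x'))\bigr)\,W'(h)\,dx'\,dh.
\]
To justify changing the order of integration, observe that the last $n-1$ rows of $w(h,(0,x'))$ have only one nonzero maximal
minor, namely $\pm\det h$. Thus $|a_1|=1$ in (\ref{e:supp}), and $(h,x')$ is confined to a set which is compact modulo $N_j$
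and independent of $Y$.

We apply Theorem~\ref{t:jpss}(ii) to $W_Y^\xi$ and $W'$. We have
\[
W_Y^\xi(\diag(h,1_{n-j}))=\phi(\diag(h,1_{n-j})\,u_\xi),
\]
so by property (c) the integral multiplying the $\gamma$-factor depends on neither $s$ nor $Y$. Consequently, up to a factor
independent of $Y$, the number $D_Y$ is one of the coefficients in the expansion of $\gamma(s,\pi_Y\times\tau^\vee,\psi)$ in
powers of $T^{-1}$. By (\ref{e:L}) and (\ref{e:eps}),
\[
\omega_Y(z)\,\gamma(s,\pi_Y\times\tau^\vee,\psi)
=Q(T,Y)\prod_i\Bigl((\det Y_i)^{e_i/t_i}\prod_{b\in B_i}\det\bigl(1-b\,(q_FT)^{-t_i}Y_i^{-1}\bigr)^{-1}\Bigr),
\]
where $Q$ is a Laurent polynomial in $T$ and a symmetric polynomial in the eigenvalues of each $Y_i$. If $|B_i|<m_i$ and
$e_i>0$ for some $i$, then by Lemma~\ref{l:cauchy} every coefficient of this expression has integral zero over $H$, contrary
to (\ref{e:nonzero}). Thus
\begin{equation}\label{e:ineq}
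|B_i|<m_i\ \Longrightarrow\ -\val z\ge\frac{a(\sigma_i\times\tau^\vee)}{n_i}+j\,\nu(\psi).
\end{equation}

Let $V'$ be the local type obtained from the parameter of $\tau$ by discarding the monodromy operator and restricting to $I$.
It has $\det V'=\chi$. Choose $A$ as in Corollary~\ref{c:tree}, and let $\sigma_i$ be the representation whose restriction to
$I$ contains $A$. Then $|B_i|\le[V':A]<[V:A]=m_i$. Discarding the monodromy operator cannot increase a conductor, the summands
of $\sigma_i|_I$ are conjugate under Frobenius, and $V'$ is isomorphic to its conjugates. Therefore
\[
\frac{a(\sigma_i\times\tau^\vee)}{n_i}\ge\frac{a(V',\sigma_i|_I)}{n_i}=\frac{a(V',A)}{\dim A}\ge j\,c(V),
\]
and the last inequality is strict unless $V'$ is proportional to $V$. The theorem now follows from (\ref{e:ineq}).
\end{proof}

\section{The Poincar\'e series}\label{s:poin}
We return to the global field $K$, with ring of ad\`eles $\A$. We now write $G=\GL_n$, and let $N=N_n$ and $N_j$ denote the
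algebraic groups of unitriangular matrices. Adelic quotients of unipotent groups are given volume $1$. Fix a nontrivial character
$\psi=\prod_v\psi_v$ of $\A/K$. It corresponds to a differential on $C$, so
\[
\sum_v\deg v\cdot\nu(\psi_v)=2g_C-2.
\]

Let $V$ be a type of rank $n$. Choose a finite set $S$ of places, outside which $V_v$ is trivial and $\nu(\psi_v)=0$. Let $f_v$
be the function attached to $V_v$ in Section~\ref{s:whit}, using Lemma~\ref{l:family} for $v\in S$ and the spherical case for
$v\notin S$. Put $f=\prod_vf_v$ and
\[
\Po(g)=\sum_{\gamma\in N(K)\backslash G(K)}f(\gamma g),\qquad g\in G(\A).
\]
By Theorem~\ref{t:pair} the support of $f$ is compact modulo $N(K)$. Hence the sum is locally finite, and $\Po$ is a compactly
supported function on $G(K)\backslash G(\A)$. It is right invariant under an open subgroup, and it vanishes unless $|\det g|=1$.

\begin{thm}\label{t:coeff}
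If $V$ is primitive and $\kappa(V)\ge0$, then
\[
\int_{N(K)\backslash N(\A)}\Po(u)\,\psi(u)^{-1}\,du=q-1.
\]
\end{thm}

\begin{proof}
We divide the sum defining $\Po$ into the double cosets $N(K)\gamma N(K)$, with $\gamma$ a monomial matrix. Such a double coset
contributes zero to the integral unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ for all $u\in N(\A)\cap\gamma^{-1}N(\A)\gamma$. It is
well known that this forces $\gamma$ to be block antidiagonal, with scalar matrices as its blocks, see for example \cite{Friedberg}.
Thus either $\gamma$ is a scalar, or its upper right block is $z1_{n-j}$ with $z\in K^*$ and $1\le j<n$.

The scalars contribute $\sum_{z\in K^*}f(z)$. Here $f(z)=0$ unless $z$ is a unit at every place, in which case $z\in\F_q^*$ and
$f(z)=\delta(V)(z)=1$. This gives $q-1$.

For $1\le j<n$, let $\Gamma_j$ be the union of the cosets $N(K)\,z\,w(h,x)$, where $z\in K^*$, $h\in N_j(K)\backslash\GL_j(K)$
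and $x$ has entries in $K$. These cosets are distinct. The sets $\Gamma_j$ are disjoint unions of double cosets, and between them
they contain all the remaining double cosets which can contribute. We show that the contribution of each $\Gamma_j$ is zero.

Write $u\in N(\A)$ as a product
$\bigl(\begin{smallmatrix}1_j&x\\0&1_{n-j}\end{smallmatrix}\bigr)\diag(u_1,u_2)$, and combine the sum over $x$ with the integral
over the first factor. We have
\[
w(h,x)\diag(u_1,u_2)=\diag(u_2,1_j)\,w(hu_1,u_1^{-1}xu_2),
\]
and $u_1^{-1}xu_2$ has the same $(j,1)$ entry as $x$. Hence the contribution of $\Gamma_j$ is a constant multiple of
\[
\int_{N_j(K)\backslash N_j(\A)}\ \sum_{z\in K^*}\ \sum_{h\in N_j(K)\backslash\GL_j(K)}\ \prod_vJ_v(z,hu_1)\;\psi(u_1)^{-1}\,du_1,
\]
where $J_v$ is the integral of Section~\ref{s:kloo} at the place $v$. Expand each $J_v$ into its components $J_{v,\chi_v}$. For
a given $z$, only the trivial character occurs at almost all places. The sum over $h$ is invariant under multiplication by $\F_q^*$,
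so we need only keep the products $\prod_vJ_{v,\chi_v}$ in which $\prod_v\chi_v$ is trivial on $\F_q^*$.

Suppose that one of these products is nonzero. By the product formula and Theorem~\ref{t:kloo},
\begin{equation}\label{e:product}
0=-\sum_v\deg v\cdot\val_vz\ \ge\ j\sum_v\deg v\cdot\bigl(c(V_v)+\nu(\psi_v)\bigr)=j\,\kappa(V)\ge0.
\end{equation}
Thus equality holds in Theorem~\ref{t:kloo} at every place. We obtain local types $V'_v$ of rank $j$, proportional to $V_v$, with
$\det V'_v=\chi_v$. They form a proper subtype $V'$ of $V$ with $\delta(V')=1$, which is impossible since $V$ is primitive.
\end{proof}

\begin{lem}\label{l:cusp}
If $V$ is primitive, then $\Po$ is cuspidal.
\end{lem}

\begin{proof}
Let $\Po_j$ be the constant term of $\Po$ along the standard parabolic subgroup with Levi factor $\GL_j\times\GL_{n-j}$, where
$1\le j<n$. Fix $g\in G(\A)$, and consider the function
\[
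\beta(c)=\Po_j\bigl(\diag(c1_j,1_{n-j})\,g\bigr),\qquad c\in\prod_v\OO_v^*.
\]
It is locally constant and invariant under $\F_q^*$, so it is a linear combination of characters $\prod_v\chi_v$ which are trivial
on $\F_q^*$. Suppose that one such character occurs.

If $v\notin S$, then $\Po_j$ is right invariant under $\GL_n(\OO_v)$, and the Iwasawa decomposition shows that $\chi_v$ is trivial.
If $v\in S$, then $f_v$ lies in a homomorphic image of the representation $M$ used in the proof of Lemma~\ref{l:family}. Namely,
one sends a vector $m$ to the function whose value at $g$ is the integral of $\theta(gm)$ over the $y_{ik}$, against the density
given by Weyl's integration formula for $H$. Forming the Poincar\'e series and then its constant term commutes with right translation,
and the value of the constant term at $1$ factors through the Jacquet module at $v$. Thus $\chi_v$ occurs in the action of
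$\OO_v^*\cdot1_j$ on the Jacquet module of $M$. By the geometric lemma \cite[\S2]{BZ}, it is the product of the central characters
of some of the inducing supercuspidal representations, of total rank $j$. In other words $\chi_v=\det V'_v$, for some local type
$V'_v$ of rank $j$ which is a summand of $V_v$.

We have found a proper subtype $V'$ with $\delta(V')=1$, a contradiction. Hence $\beta=0$, and so $\Po_j(g)=0$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}
Choose an id\`ele $\alpha$ with $|\alpha|=q^{-1}$, and let $\mathcal Y=G(K)\alpha^\Z\backslash G(\A)$. We fix a Haar measure on
$G(\A)$, and write $\langle-,-\rangle$ for the inner product of functions on $\mathcal Y$. The measures on the local quotients
$N(K_v)\backslash G(K_v)$ are chosen so that the image of $\GL_n(\OO_v)$ has volume $1$ for almost all $v$, and so that their product
is the quotient measure on $N(\A)\backslash G(\A)$.

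The space of cusp forms on $\mathcal Y$ is the orthogonal direct sum, with multiplicity one, of the cuspidal representations $\pi$ whose
central character is trivial on $\alpha$. Cusp forms have compact support in $\mathcal Y$, and those fixed by a given open subgroup form
a finite-dimensional space. Any $\varphi\in\pi$ is determined by its Whittaker function
\[
W_\varphi(g)=\int_{N(K)\backslash N(\A)}\varphi(ug)\,\psi(u)^{-1}\,du,
\]
and $\pi$ is spanned by the \emph{factorizable} vectors, those for which $W_\varphi=\prod_vW_v$ with $W_v\in\WW(\pi_v,\psi_v)$.

By Lafforgue's theorem \cite[VI.9, VI.10, VII.5]{Lafforgue}, these $\pi$ correspond bijectively to the irreducible $n$-dimensional
$\ell$-adic representations $\rho_\pi$ of the Weil group of $K$ which are unramified almost everywhere and have determinant trivial on
$\alpha$. (For the passage between the Weil group and the Galois group see \cite[1.3]{WeilII}.) The bijection is compatible with the local
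correspondence at every place, and all the $\pi_v$ are tempered.

From now on $T=q^{-s}$. The next lemma is the Rankin--Selberg formula for the inner product, due to Jacquet and Shalika \cite[\S4]{JS}.
We include the calculation since the exact constant matters.

\begin{lem}\label{l:norm}
Let $\varphi,\varphi'\in\pi$ be factorizable, with Whittaker functions $\prod_vW_v$ and $\prod_vW'_v$. Then
$Z(T)=\prod_v\Psi(s,W_v,W'_v)$ is a rational function of $T$, and
\[
\lim_{T\to1}(1-T)Z(T)=-\frac1n\langle\varphi,\varphi'\rangle.
\]
\end{lem}

\begin{proof}
Let $\Phi$ be the characteristic function of $\prod_v\OO_v^n$. For $\operatorname{Re}s\gg0$, the usual unfolding by means of the Fourier
expansion of a cusp form gives
\[
Z(T)=\int_{G(K)\backslash G(\A)}\varphi(g)\overline{\varphi'(g)}\sum_{0\ne\xi\in K^n}\Phi(\xi g)\,|\det g|^s\,dg.
\]
If $|\det g|=q^{-m}$, the inner sum counts the nonzero sections of a vector bundle of rank $n$ and degree $m$ on $C$. As $g$ runs through the
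support of $\varphi$, only finitely many bundles arise, up to twisting by powers of a line bundle of degree one. Thus the sum is zero for
$m\ll0$, and by Riemann--Roch it is $q^{m+n(1-g_C)}-1$ for $m\gg0$.

Let $b_m$ be the integral of $\varphi\overline{\varphi'}$ over the part of $G(K)\backslash G(\A)$ where $|\det g|=q^{-m}$. Then $b_{m+n}=b_m$
and $b_1+\dots+b_n=\langle\varphi,\varphi'\rangle$. Up to a Laurent polynomial, $Z(T)$ is equal to
\[
q^{n(1-g_C)}\sum_{m\ge0}b_m(qT)^m-\sum_{m\ge0}b_mT^m.
\]
The first series is a rational function with no pole at $T=1$, and the second gives the stated limit.
\end{proof}

The part of $G(K)\backslash G(\A)$ where $|\det g|=1$ embeds in $\mathcal Y$, so we can regard $\Po$ as a function on $\mathcal Y$. If $V$ is
primitive, then by Lemma~\ref{l:cusp} it is a finite sum
\[
\Po=\sum_\pi\Po_\pi,\qquad\Po_\pi\in\pi.
\]
For a factorizable vector $\varphi\in\pi$, unfolding the Poincar\'e series gives
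\begin{equation}\label{e:unfold}
\langle\varphi,\Po_\pi\rangle=\langle\varphi,\Po\rangle=\prod_v\int_{N(K_v)\backslash G(K_v)}W_v\overline{f_v}.
\end{equation}
By Theorem~\ref{t:pair} it follows that $\Po_\pi=0$ unless $\pi$ has type $V$, by which we mean that $\pi_v$ has type $V_v$ for all $v$.

\begin{proof}[Proof of Theorem~\ref{t:exist}]
By Theorem~\ref{t:coeff} the function $\Po$ is nonzero. Hence $\Po_\pi\ne0$ for some $\pi$, and this $\pi$ has type $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mass}]
Let $\pi$ have type $V$. Then $\rho=\rho_\pi$ is geometrically irreducible. For otherwise it would become reducible over a finite extension of
$\F_q$, and a summand would define a proper subtype over that extension, with $\delta=1$. Thus $\rho$ defines an element of $E(V)$. Conversely,
each element of $E(V)$ has exactly $n$ twists with determinant trivial on $\alpha$, and by Schur's lemma no two of them are isomorphic. Therefore
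each element of $E(V)$ comes from exactly $n$ representations $\pi$.

Since $\pi_v$ is tempered and has type $V_v$, it is one of the representations $\pi_{X_v}$ of Section~\ref{s:whit}. Let $\varphi_\pi\in\pi$ be the
vector with Whittaker function $\prod_vW_{X_v}$. For any factorizable $\varphi\in\pi$ we have
\[
\prod_v\Psi(s,W_v,W_{X_v})=L(s,\pi\times\pi^\vee)\prod_v\frac{\Psi(s,W_v,W_{X_v})}{L(s,\pi_v\times\pi_v^\vee)}.
\]
The factors in the last product are Laurent polynomials in $T$, and almost all of them are equal to $1$ by the unramified computation
\cite[\S2]{JS}. By Theorem~\ref{t:pair} and (\ref{e:unfold}), the value of this product at $T=1$ is $\langle\varphi,\Po_\pi\rangle$. On the other
hand, Grothendieck's formula gives
\[
L(s,\pi\times\pi^\vee)=\frac{\det(1-T\Frob\mid H^1(\rho))}{(1-T)(1-qT)}.
\]
Multiplying by $1-T$ and using Lemma~\ref{l:norm}, we obtain
\[
\frac1n\langle\varphi,\varphi_\pi\rangle=\frac{h(\rho)}{q-1}\langle\varphi,\Po_\pi\rangle.
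\]
Since $h(\rho)$ is real and nonzero, and the factorizable vectors span $\pi$, it follows that
\begin{equation}\label{e:expand}
\Po=\frac{q-1}{n}\sum_{\pi\text{ of type }V}\frac{\varphi_\pi}{h(\rho_\pi)}.
\end{equation}
Now take the Whittaker function of each side and evaluate it at $1$. On the left we get $q-1$, by Theorem~\ref{t:coeff}. On the right each
$\varphi_\pi$ gives $1$, so we get $(q-1)\sum_{\rho\in E(V)}1/h(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hecke}]
Include the places $x_k$ in $S$. At $x=x_k$ we have $H=U(n)$, and with $\lambda=\lambda^{(k)}$ we replace $f_x$ by
\[
\int_Hs_\lambda(Y)\,W_Y(g)\,dY.
\]
Since $s_\lambda$ is regular and homogeneous of degree zero, this function is still supported where $|\det g|=1$. The proof of
Theorem~\ref{t:pair} applies to it, with $R(T,Y)$ multiplied by $\overline{s_\lambda(Y)}$ and the final integral over $X$ weighted by
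$s_\lambda(X)$. Thus it has compact support modulo $N(K_x)$, and the formula in that theorem acquires a factor $\overline{s_\lambda(X)}$.
Lemma~\ref{l:cusp} is unaffected. Hence (\ref{e:expand}) holds with the term for $\pi$ multiplied by
$\prod_ks_{\lambda^{(k)}}(\rho_\pi(\Frob_{x_k}))$. It remains to show that the integral in Theorem~\ref{t:coeff} is now zero.

The scalars contribute nothing, since $f_x(1)=\int_Hs_\lambda(Y)\,dY=0$. In the proof of Theorem~\ref{t:kloo} at $x$, the expression to be
integrated over $H$ is multiplied by $s_\lambda(Y)$, which is $(\det Y)^{\lambda_n}$ times a polynomial. There is only one index $i$, it has
$n_i=t_i=1$, and $|B_i|\le j<n=m_i$. Thus Lemma~\ref{l:cauchy} shows that $J_x(z,-)=0$ unless $e_i+\lambda_n\le0$, and this implies that
\[
-\val_xz\ge j\,\nu(\psi_x)-|\lambda_n|.
\]
In place of (\ref{e:product}), a nonzero contribution from $\Gamma_j$ would therefore give
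\[
0\ge j\,\kappa(V)-\sum_k|\lambda^{(k)}_n|\deg x_k,
\]
contrary to the hypothesis.
\end{proof}

\end{document}
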